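\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\newcommand{\cL}{\mathfrak L}
\newcommand{\cX}{\mathfrak X}
\newcommand{\cM}{\mathfrak M}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}

\title[$X_p$ inequalities for Banach targets]{Metric $X_p$ Inequalities for Arbitrary Banach Targets: $K$-Convexity and the Critical Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In $L_p$, the $X_p$ inequality for Rademacher chaos and the metric $X_p$ inequality at scale $m\geq\sqrt{n/k}$ are known with the optimal constant $p/\log p$. We study both for an arbitrary Banach target. The chaos inequality holds if and only if the target is $K$-convex and satisfies the linear $X_p$ inequality, and our bound retains the order $p/\log p$. For $p>2$, the linear inequality alone implies the metric inequality for all $m\geq n^\gamma\sqrt{n/k}$ if and only if $\gamma>1/p$. The previously known exponent was $\gamma=1$. The scale $\sqrt{n/k}$ fails even in a space of cotype $2$. To show this, we prove that every metric space embeds coarsely into a Banach space of cotype $2$.
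\end{abstract}

\maketitle

\section{Introduction and main results}

The metric $X_p$ inequality of Naor and Schechtman \cite{NS} bounds long jumps along $k$ random coordinates of a discrete torus in terms of unit steps. Its applications depend on the constant and on the length $m$ of the jumps. For $L_p$-valued maps both are now understood. Naor \cite{Naor} reached the optimal scale $m\geq\sqrt{n/k}$ through an inequality for Rademacher chaos. Zhang and Yang \cite{ZY} and Areshidze \cite{Are} obtained the optimal constant $p/\log p$ in both inequalities. It is natural to ask whether these two nonlinear inequalities hold in every Banach space that satisfies their linear model. We show that they do not, and we identify what is missing in each case.

Throughout, $X\neq\{0\}$ is a real Banach space, $2\leq p<\infty$, and $\beta_p=p/\log p$. Given $k\in[n]$, we put $t=k/n$ and let $S$ be a uniform $k$-subset of $[n]$. The letters $\eps,\xi,\eta$ denote independent uniform points of $\Omega_n=\{-1,1\}^n$, and $\eps_S=\sum_{j\in S}\eps_je_j$. One calls $X$ an \emph{$X_p$ Banach space} if there is a finite $L$ such that, for all $n$, $k$ and $v_1,\dots,v_n\in X$,
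\begin{equation}\label{eq:linear}
 \Big(\E\Big\|\sum_{j\in S}\eps_jv_j\Big\|^p\Big)^{1/p}
 \leq L\bigg[\Big(t\sum_{j=1}^n\|v_j\|^p\Big)^{1/p}
 +\sqrt t\Big(\E\Big\|\sum_{j=1}^n\eps_jv_j\Big\|^p\Big)^{1/p}\bigg].
\end{equation}
Let $\cL_p(X)$ be the least such $L$. To separate the geometry of $X$ from the growth of moments, let $\lambda_p(X)$ be the least $\lambda$ such that always
\begin{equation}\label{eq:first}
 \E\Big\|\sum_{j\in S}\eps_jv_j\Big\|\leq\lambda\,[v],\qquad
 [v]:=\Big(t\sum_{j=1}^n\|v_j\|^p\Big)^{1/p}
 +\sqrt t\Big(\E\Big\|\sum_{j=1}^n\eps_jv_j\Big\|^2\Big)^{1/2}.
\end{equation}
Lemma~\ref{lem:sampling} shows that these two constants are finite simultaneously. It also gives $\lambda_p(X)\leq\sqrt2\,C_2(X)$, where the cotype $2$ constant $C_2(X)$ is the least $C$ with $(\sum\|v_j\|^2)^{1/2}\leq C\,\E\|\sum\eps_jv_j\|$.

For $h:\Omega_n\to X$, let $\|h\|_p$ be the norm in $L_p(\Omega_n;X)$, let $P_Sh$ be the average of $h$ over the coordinates outside $S$, and let $D_jh=h-P_{[n]\setminus\{j\}}h$. Denote by $\cX_p(X)\in(0,\infty]$ the least $K$ such that, for all $n$, $k$ and all mean-zero $h$,
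\begin{equation}\label{eq:chaos}
 \big(\E_S\|P_Sh\|_p^p\big)^{1/p}\leq K\bigg[\Big(t\sum_{j=1}^n\|D_jh\|_p^p\Big)^{1/p}+\sqrt t\,\|h\|_p\bigg].
\end{equation}
Let $K(X)$ be the norm of the Rademacher projection on $L_2(X)$. Let $T_r(X)$ be the least $T$ with $(\E\|\sum\eps_jv_j\|^2)^{1/2}\leq T(\sum\|v_j\|^r)^{1/r}$, and set
\[
 \kappa(X)=K(X)\inf_{1<r\leq2}\frac r{r-1}T_r(X).
\]
By Pisier's theorem \cite{Pis}, $\kappa(X)<\infty$ if and only if $X$ is $K$-convex, if and only if $X$ does not contain the spaces $\ell_1^N$ uniformly.

\begin{theorem}[The chaos inequality for arbitrary targets]\label{thm:chaos}
The constant $\cX_p(X)$ is finite if and only if $X$ is a $K$-convex $X_p$ Banach space. With a universal constant $C$,
\[
 \cX_p(X)\leq C\,\kappa(X)\,\lambda_p(X)\,\frac p{\log p}.
\]
\end{theorem}

For the metric statements, let $x$ be uniform in $G=\Z_{8m}^n$. For $f:G\to X$ put $d_j(f)=(\E\|f(x+e_j)-f(x)\|^p)^{1/p}$ and
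\[
 A(f)=\Big(t\sum_{j=1}^nd_j(f)^p\Big)^{1/p},\qquad
 B(f)=\big(\E\|f(x+\eps)-f(x)\|^p\big)^{1/p}.
\]
For $\gamma\geq0$, let $\cM_p(X;\gamma)$ be the least $K$ such that
\begin{equation}\label{eq:metric}
 \big(\E\|f(x+4m\eps_S)-f(x)\|^p\big)^{1/p}\leq Km\big[A(f)+\sqrt t\,B(f)\big]
\end{equation}
for all $n$, $k$, all integers $m\geq n^\gamma\sqrt{n/k}$, and all $f$. The sharp scale corresponds to $\gamma=0$.

\begin{theorem}[The metric inequality at the sharp scale]\label{thm:sharp}
One has $\cM_p(X;0)\leq12\,\cX_p(X)$. In particular, every $K$-convex $X_p$ Banach space satisfies \eqref{eq:metric} for $m\geq\sqrt{n/k}$. Moreover, $\cM_p(L_1;0)\leq Cp/\log p$ with $C$ universal, although $\cX_p(L_1)=\infty$.
\end{theorem}

Inequalities \eqref{eq:linear}, \eqref{eq:chaos} and \eqref{eq:metric} pass from $X$ to $L_p(\nu;X)$ without loss, by Fubini's theorem and Minkowski's inequality. Hence the case $X=\R$ contains the upper bounds of \cite[Theorems 1.1 and 1.3]{ZY}. The scalar lower bounds \cite[Theorem~1.4]{ZY} apply to every $X$. Thus both constants have the exact order $p/\log p$ for each fixed $K$-convex space of cotype $2$, such as $L_q$ or the Schatten class $S_q$ with $1<q\leq2$.

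For a general $X_p$ Banach space, the argument of \cite{NS} gives \eqref{eq:metric} at scales of order $n^{3/2}/\sqrt k$, which corresponds to $\gamma=1$. Our main result finds all the admissible exponents.

\begin{theorem}[The critical scale]\label{thm:critical}
Let $2<p<\infty$ and $\gamma\geq0$. Then $\cM_p(X;\gamma)<\infty$ for every $X_p$ Banach space $X$ if and only if $\gamma>1/p$. More precisely:
\begin{enumerate}
\item if $\gamma>1/p$, then $\cM_p(X;\gamma)$ is bounded in terms of $\gamma-1/p$ and $\cL_p(X)$ alone, and this also holds for $p=2$;
\item there is an $X_p$ Banach space with $\cM_p(X;1/p)=\infty$.
\end{enumerate}
\end{theorem}

Cotype $2$ implies \eqref{eq:linear} for all $p$ at once, yet it does not imply the sharp scale.

\begin{theorem}[Targets of cotype $2$]\label{thm:cotype}
Every metric space $(M,d)$ admits a map $\phi$ into a Banach space $Y$ with $C_2(Y)\leq19$ such that, with universal constants,
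\begin{equation}\label{eq:log}
 \|\phi(x)-\phi(y)\|\asymp\log(2+d(x,y))\qquad(x\neq y).
\end{equation}
Consequently, there is a Banach space $X$ of cotype $2$ with $\cM_p(X;0)=\infty$ for every $p\geq2$.
\end{theorem}

Theorem~\ref{thm:chaos} starts from the decomposition $h=\sum_jD_j\Delta^{-1}h$ used in \cite{ZY}. Theorem~\ref{thm:critical} needs a different mechanism. We smooth $f$ along all dyadic blocks of a randomly signed and ordered set of coordinates. We then apply \eqref{eq:linear} a bounded number of times, to derivatives along blocks of different sizes, and remove the smoothing only at the end.

Section~\ref{sec:chaos} proves the upper bound for chaos. Section~\ref{sec:metric} proves the metric inequalities. Section~\ref{sec:optimal} contains the three counterexamples, and Section~\ref{sec:remarks} discusses earlier work.

\section{Inverse gradients and the chaos inequality}\label{sec:chaos}

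\subsection{The inverse-gradient estimate}

Let $h=\sum_{A\neq\varnothing}\widehat h(A)W_A$ be the Walsh expansion of a mean-zero $h:\Omega_n\to X$. Put $g_j=D_j\Delta^{-1}h=\sum_{A\ni j}|A|^{-1}\widehat h(A)W_A$. As in \cite{ZY}, for every $T\subseteq[n]$,
\begin{equation}\label{eq:factor}
 \sum_{j=1}^ng_j=h,\qquad P_Th=P_T\sum_{j\in T}g_j,\qquad \|g_j\|_p\leq\|D_jh\|_p.
\end{equation}
The identities follow by comparing coefficients. The inequality holds because $g_j$ is the average over $\rho\in[0,1]$ of the images of $D_jh$ under the Markov operators $W_A\mapsto\rho^{|A\setminus\{j\}|}W_A$.

\begin{lemma}\label{lem:gradient}
One has $\big\|(\E_\xi\|\sum_j\xi_jg_j(\eps)\|^2)^{1/2}\big\|_{L_p(\eps)}\leq2\kappa(X)\|h\|_p$.
\end{lemma}

\begin{proof}
Fix $\eps$. For $U\subseteq[n]$, let $H_U(\eta)=h(\eps_{U^c}+\eta_U)$ and $a_j(U)=\E_\eta[\eta_jH_U(\eta)]$. Thus $a_j(U)=0$ for $j\notin U$. Let $U$ contain each index independently with probability $\tau$. If $h=W_A$, then $\E_Ua_j(U)=\1_{\{j\in A\}}\tau(1-\tau)^{|A|-1}\eps_jW_A(\eps)$. By linearity,
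\begin{equation}\label{eq:integral}
 \eps_jg_j(\eps)=\int_0^1\E_Ua_j(U)\,\frac{d\tau}\tau.
\end{equation}
Put $N=\lfloor1/\tau\rfloor\geq1/(2\tau)$, and choose pairwise disjoint random sets $U_1,\dots,U_N$, each distributed as $U$. Given these sets, the vectors $x_i=\sum_j\xi_ja_j(U_i)$ are independent and symmetric. Type $r$, H\"older's inequality and $K$-convexity give
\[
 \E_\xi\Big\|\sum_ix_i\Big\|^2\leq T_r(X)^2N^{2/r-1}\sum_i\E_\xi\|x_i\|^2
 \leq T_r(X)^2K(X)^2N^{2/r-1}\sum_i\E_\eta\|H_{U_i}\|^2.
\]
The average of $N^{-1}\sum_ix_i$ over the sets is $\sum_j\xi_j\E_Ua_j(U)$. Hence
\[
 \frac1\tau\Big(\E_\xi\Big\|\sum_j\xi_j\E_Ua_j(U)\Big\|^2\Big)^{1/2}
 \leq2\tau^{-1/r}T_r(X)K(X)\big(\E_{U,\eta}\|H_U\|^2\big)^{1/2}.
\]
By Jensen's inequality, the last factor has $L_p(\eps)$ norm at most $\|h\|_p$. Integrate in $\tau$ and use \eqref{eq:integral}.
\end{proof}

\subsection{Sampling}

Let $\sigma_1,\dots,\sigma_n$ be independent $\{0,1\}$-valued variables of mean $t$, and let $S'=\{j:\sigma_j=1\}$. Since $k$ is a median of $|S'|$ \cite{KB}, every increasing set function $\psi\geq0$ satisfies
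\begin{equation}\label{eq:median}
 \E\psi(S)\leq2\,\E\psi(S').
\end{equation}
We use Talagrand's inequality \cite[Theorem~6.20]{LT}: independent mean-zero vectors $Z_j$ in any Banach space satisfy
\[
 \Big(\E\Big\|\sum_jZ_j\Big\|^p\Big)^{1/p}\leq C\beta_p\Big[\E\Big\|\sum_jZ_j\Big\|+\big(\E\max_j\|Z_j\|^p\big)^{1/p}\Big].
\]

\begin{lemma}\label{lem:sampling}
With a universal $C$, all $v_1,\dots,v_n\in X$ satisfy
\begin{align}
 \Big(\E\Big\|\sum_j\sigma_jv_j\Big\|^p\Big)^{1/p}&\leq t\Big\|\sum_jv_j\Big\|+C\beta_p\lambda_p(X)[v],\label{eq:sampling}\\
 \Big(\E\Big\|\sum_{j\in S}\eps_jv_j\Big\|^p\Big)^{1/p}&\leq C\beta_p\lambda_p(X)[v].\label{eq:upgrade}
\end{align}
Also $\cL_p(X)\leq C\beta_p\lambda_p(X)$, $\lambda_p(X)\leq C\sqrt p\,\cL_p(X)$, and $\lambda_p(X)\leq\sqrt2\,C_2(X)$.
\end{lemma}

\begin{proof}
Take $Z_j=(\sigma_j-t)v_j$. Then $\E\max\|Z_j\|^p\leq t\sum\|v_j\|^p$, and symmetrization gives $\E\|\sum Z_j\|\leq2\E\|\sum_{j\in S'}\eps_jv_j\|$. Split $S'$ at random into $\lceil|S'|/k\rceil$ sets of size at most $k$. The expected number of sets is at most $2$, and Rademacher averages increase with the index set. So $\E\|\sum Z_j\|\leq4\lambda_p(X)[v]$. The case $n=k=1$ shows that $\lambda_p(X)\geq1/2$, and \eqref{eq:sampling} follows.

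Apply \eqref{eq:sampling} to $\eps_jv_j$ and take the $L_p(\eps)$ norm. By \eqref{eq:median} and Kahane's inequality, whose constant is $O(\sqrt p)=O(\beta_p)$, this gives \eqref{eq:upgrade} and hence the bound on $\cL_p(X)$. The converse comparison is again Kahane's inequality.

Finally, choose $\lfloor n/k\rfloor\geq1/(2t)$ disjoint uniform $k$-sets and apply cotype $2$ to the corresponding signed sums. This yields $\E\|\sum_{j\in S}\eps_jv_j\|^2\leq2tC_2(X)^2\,\E\|\sum_j\eps_jv_j\|^2$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:chaos}]
By \eqref{eq:median} and \eqref{eq:factor},
\[
 \E_S\|P_Sh\|_p^p\leq2\,\E_{S'}\|P_{S'}h\|_p^p\leq2\,\E_{\eps,\sigma}\Big\|\sum_j\sigma_jg_j(\eps)\Big\|^p.
\]
Apply \eqref{eq:sampling} to $v_j=g_j(\eps)$ and take the $L_p(\eps)$ norm. By \eqref{eq:factor} and Lemma~\ref{lem:gradient}, the left side of \eqref{eq:chaos} is at most
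\[
 2t\|h\|_p+C\beta_p\lambda_p(X)\Big[\Big(t\sum_j\|D_jh\|_p^p\Big)^{1/p}+2\kappa(X)\sqrt t\,\|h\|_p\Big].
\]
Since $t\leq\sqrt t$ and $\kappa(X)\geq1$, the bound follows. The converse is Proposition~\ref{prop:necessary}.
\end{proof}

\section{Deduction of the metric inequalities}\label{sec:metric}

Fix $f:G\to X$, and write $A,B,d_j$ for $A(f),B(f),d_j(f)$. For $T\subseteq[n]$, the vector $2\eps_T$ is the sum of the two uniform sign vectors $\eps_T\pm\eps_{T^c}$. Therefore
\begin{equation}\label{eq:even}
 \big(\E\|f(x+2\eps_T)-f(x)\|^p\big)^{1/p}\leq2B.
\end{equation}

\subsection{The sharp scale}

\begin{proof}[Proof of the first assertion of Theorem~\ref{thm:sharp}]
This is Naor's transference \cite[Section~2]{Naor}. Let $f_S(x)=\E_\eta f(x+2\eta_{S^c})$ and $h_x(\eps)=f(x+2\eps)-f(x-2\eps)$. The function $h_x$ is odd, and $P_Sh_x(\eps)=f_S(x+2\eps_S)-f_S(x-2\eps_S)$.

By \eqref{eq:even}, $\|f-f_S\|_{L_p(G;X)}\leq2B$. Dividing the long jump into $m$ equal steps, we bound the left side of \eqref{eq:metric} by $4B+m(\E_{x,S}\|P_Sh_x\|_p^p)^{1/p}$. The triangle inequality gives $(\E_x\|D_jh_x\|_p^p)^{1/p}\leq4d_j$ and $(\E_x\|h_x\|_p^p)^{1/p}\leq4B$. The total is thus at most $4B+4m\cX_p(X)(A+\sqrt tB)$. It remains to note that $m\sqrt t\geq1$ and $\cX_p(X)\geq1/2$.
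\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp} for $L_1$]
We borrow the idea of smoothing cuts nonlinearly from \cite{CWX}. By the cut decomposition of finite subsets of $L_1$, assume that each $f(x)$ is a $\{0,1\}$-valued function on a finite weighted set. Put $F_0(y)=f(x+2\lfloor y\rfloor)$ for $y\in\R^n$, with the integer part taken coordinatewise. Write $\|\cdot\|_*$ for the $L_p(L_1)$ norm with $x\in G$ and $y\in[0,1)^n$ uniform. For all the functions below, this norm is unchanged by translations in $y$.

Let $\varphi(y)=\prod_j\cos^2(\pi y_j/2)$ on $[-1,1]^n$, and put $u=\varphi*F_0$ and $F=3u^2-2u^3$. If $y'$ has density $\varphi$, then $\lfloor y+y'\rfloor$ has the law of $\eps_T$ for an independent random set $T$. So $\|u-F_0\|_*\leq2B$ by \eqref{eq:even}. The one-dimensional factor of $\varphi$ has total variation $2$, which gives $\|\partial_ju\|_*\leq4d_j$. Its Fisher information is $\pi^2$, so $\|\partial_w\varphi\|_{L_1}\leq\pi$ for Euclidean unit vectors $w$, and $|\nabla u|\leq\pi$ pointwise. Since $F_0\in\{0,1\}$ and $0\leq u\leq1$,
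\[
 |F-F_0|\leq\tfrac32|u-F_0|,\quad |\partial_jF|\leq\tfrac32|\partial_ju|,\quad
 |\nabla F|\leq6\pi u(1-u)\leq6\pi|u-F_0|.
\]
The left side of \eqref{eq:metric} is therefore at most $6B+2m(\E\|\sum_{j\in S}\eps_j\partial_jF\|_*^p)^{1/p}$. Apply \eqref{eq:upgrade} at each $(x,y)$, using $C_2(L_1)\leq\sqrt2$ and $(\E\|\sum_j\eps_j\partial_jF\|_{L_1}^2)^{1/2}\leq\||\nabla F|\|_{L_1}$. The result is $6B+C\beta_pm(A+\sqrt tB)$, as required.
\end{proof}

\subsection{A symmetric seminorm}

We turn to Theorem~\ref{thm:critical}(1). Let $L=\max\{1,\cL_p(X)\}$, let $N=2^d$ be the largest power of two not exceeding $n$, and put $a=(n^{-1}\sum_jd_j^p)^{1/p}$. Thus $A=k^{1/p}a$.

Let $\pi:[N]\to[n]$ be a uniform injection and let $u$ be uniform in $[0,1)^n$. Put $\iota y=\sum_i\eps_iy_ie_{\pi(i)}$ for $y\in\R^N$. For a finite signed measure $\mu$ on $\R^N$, define
\[
 \tn\mu=\Big(\E_{x,u,\eps,\pi}\Big\|\int f\big(x+2\lfloor u+\iota y\rfloor\big)\,d\mu(y)\Big\|^p\Big)^{1/p},
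 \qquad \omega(y)=\tn{\delta_y-\delta_0}.
\]
This seminorm is induced by a linear map into $L_p(X)$, so it satisfies \eqref{eq:linear} with constant $L$. It is invariant under signed permutations of $\R^N$. It is also invariant under translations, since a shift of $u$ can be absorbed into the uniform pair $(x,u)$. Hence convolution with a probability measure does not increase it, and $\omega$ is subadditive.

If $\|y\|_\infty\leq1$, then $\lfloor u+\iota y\rfloor$ has the law of $\eps_T$ for an independent random set $T$. By \eqref{eq:even},
\begin{equation}\label{eq:omega}
 \omega(y)\leq2B\lceil\|y\|_\infty\rceil\quad(y\in\R^N),\qquad\text{and also}\qquad\omega(e_i)\leq2a.
\end{equation}

For a positive semidefinite matrix $\Sigma$, let $\mu_\Sigma$ be the convolution of the uniform measure on $[-\frac12,\frac12]^N$ with the centered Gaussian measure of covariance $\Sigma$. Its directional derivatives $\partial_w\mu_\Sigma$ are finite signed measures. The quantity $\tn{\partial_w\mu_\Sigma}$ does not increase when $\Sigma$ increases in the semidefinite order $\preceq$. Write $w_J$ for the indicator vector of $J\subseteq[N]$. We have
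\begin{equation}\label{eq:ends}
 \tn{\partial_{e_i}\mu_\Sigma}\leq2a,\qquad
 \tn{\partial_{w_{[N]}}\mu_\Sigma}\leq2B(1+1/\Lambda)\quad\text{if }\Sigma\succeq\Lambda^2w_{[N]}w_{[N]}^{\mathsf T}.
\end{equation}
For the first bound, $\partial_{e_i}\mu_\Sigma$ is the convolution of $\delta_0-\delta_{e_i}$ with a probability measure. For the second, let $\varphi$ be the normal density of variance $\Lambda^2$. The derivative is the convolution of a probability measure with $\int\varphi'(s)(\delta_{sw_{[N]}}-\delta_0)\,ds$. By \eqref{eq:omega}, its seminorm is at most $2B\int|\varphi'(s)|(1+|s|)\,ds\leq2B(1+1/\Lambda)$.

\subsection{Smoothing along dyadic blocks}

Fix an integer $R\geq1$. For the rest of this section, $C$ denotes constants that depend only on $R$ and $L$. Set
\[
 \theta=\tfrac12-\tfrac1p,\qquad q=2^{1+\lfloor d/R^2\rfloor},\qquad Q=q^R,\qquad\Gamma=\sqrt{q(d+1)}.
\]
Then $Q^R\geq N$ and $Q\leq2^RN^{1/R}$. The letters $b,c,\ell$ denote powers of two not exceeding $N$, and $J$ denotes a dyadic subinterval of $[N]$. Let $\ell(J)$ be the least $\ell$ with $J\subseteq[\ell]$. For $\Lambda>0$ define
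\[
 \rho_J(b,\Lambda)=\frac{\Lambda\sqrt N}{\max\{b,\ell(J)/Q\}^{\theta}\,|J|^{1/p}},\qquad
 \Sigma(b,\Lambda)=\sum_{J\subseteq[b]\text{ or }J\cap[b]=\varnothing}\rho_J(b,\Lambda)^2w_Jw_J^{\mathsf T}.
\]
Put $W(b,\Lambda)=\tn{\partial_{w_{[b]}}\mu_{\Sigma(b,\Lambda)}}$ and $Z_b=B+\sqrt N\,b^{-\theta}a$. Then $Z_b$ is nonincreasing in $b$, and
\begin{equation}\label{eq:Z}
 \sqrt{b/N}\,Z_b=b^{1/p}a+\sqrt{b/N}\,B.
\end{equation}

\begin{lemma}[Derivatives of the smoothed function]\label{lem:derivative}
If $0\leq r\leq R$ and $Q^rb\geq N$, then $W(b,\Lambda)\leq C\sqrt{b/N}\,Z_b\,(1+\Gamma^r/\Lambda)$ for every $\Lambda>0$.
\end{lemma}

\begin{proof}
For $b=N$ this follows from \eqref{eq:ends}, because $\rho_{[N]}(N,\Lambda)=\Lambda$. We induct on $r$. Let $b<N$ and $b'=\min\{Qb,N\}$, so that the inductive hypothesis applies to $b'$.

For $c\leq b$, let $\Sigma_c$ be the part of the sum $\Sigma(b,\Lambda)$ in which either $J\cap[b']=\varnothing$, or $J\subseteq[b']$ and $|J|\leq c$. For $J\subseteq[b']$, the radius $\rho_J(b,\Lambda)=\Lambda\sqrt Nb^{-\theta}|J|^{-1/p}$ depends only on $|J|$. Hence $\Sigma_c$ is invariant under permutations and sign changes of the dyadic blocks of length $c$ in $[b']$. Put $V(c)=\tn{\partial_{w_{[c]}}\mu_{\Sigma_c}}$. Then $W(b,\Lambda)\leq V(b)$ and $V(1)\leq2a$.

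Let $c<b$ and $c^+=\min\{qc,b\}$. Apply \eqref{eq:linear} to the $b'/c$ measures $\partial_{w_J}\mu_{\Sigma_c}$ with $J\subseteq[b']$ and $|J|=c$, sampling $c^+/c$ of them. By invariance, the seminorm of a signed sum of these measures depends only on the number of terms. Since $\Sigma_{c^+}\succeq\Sigma_c$, we obtain
\begin{equation}\label{eq:step}
 V(c^+)\leq L\Big[(c^+/c)^{1/p}V(c)+\sqrt{c^+/b'}\,\tn{\partial_{w_{[b']}}\mu_{\Sigma_c}}\Big].
\end{equation}

We claim that
\begin{equation}\label{eq:order}
 \Sigma_c\succeq\Sigma(b',\Lambda_c),\qquad\Lambda_c=\frac{\Lambda\,(c/b)^\theta}{\sqrt{d+1}}.
\end{equation}
Since $\rho_J(b',\Lambda_c)\leq\rho_J(b,\Lambda)$, the terms of $\Sigma(b',\Lambda_c)$ with $J\cap[b']=\varnothing$ or $|J|<c$ are dominated by the corresponding terms of $\Sigma_c$. Every other term has $J\subseteq[b']$ and $|J|=c_1\geq c$. For such $J$, the Cauchy--Schwarz inequality gives
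\[
 w_Jw_J^{\mathsf T}\preceq\frac{c_1}c\sum_{J'\subseteq J,\ |J'|=c}w_{J'}w_{J'}^{\mathsf T}.
\]
The total coefficient received in this way by a given $J'$ is
\[
 \sum_{c\leq c_1\leq b'}\frac{\Lambda_c^2N}{(b')^{2\theta}c_1^{2/p}}\cdot\frac{c_1}c
 =\frac{\Lambda_c^2N}c\sum_{c\leq c_1\leq b'}\Big(\frac{c_1}{b'}\Big)^{2\theta}
 \leq\frac{(d+1)\Lambda_c^2N}c=\rho_{J'}(b,\Lambda)^2.
\]
This proves \eqref{eq:order}, so the last seminorm in \eqref{eq:step} is at most $W(b',\Lambda_c)$.

Iterate \eqref{eq:step} over the values $c=1,q,q^2,\dots$ below $b$, of which there are at most $R^2$. This gives
\[
 W(b,\Lambda)\leq L^{R^2}\Big[2b^{1/p}a+\sqrt{b/b'}\sum_c(c^+/b)^\theta\,W(b',\Lambda_c)\Big].
\]
Insert the inductive bound for $W(b',\Lambda_c)$. Since $Z_{b'}\leq Z_b$ and $(c^+/b)^\theta/\Lambda_c\leq\Gamma/\Lambda$, the lemma follows from \eqref{eq:Z}.
\end{proof}

From now on take $\Lambda=\Gamma^R$, so that $W(b,\Lambda)\leq C\sqrt{b/N}\,Z_b$ for every $b$. Put
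\[
 M_r=(d+1)^{2r}\Lambda\sqrt Q\,N^{1/p}.
\]
Note that $M_R=(d+1)^{5R/2}QN^{1/p}\leq Cn^{1/p+2/R}$.

\begin{lemma}[Removing the smoothing]\label{lem:unsmooth}
If $0\leq r\leq R$ and $Q^rb\geq N$, then $\omega(sw_{[b]})\leq C\big(s\sqrt{b/N}+M_r\big)Z_b$ for all $s\geq0$.
\end{lemma}

\begin{proof}
For $b=N$ this follows from \eqref{eq:omega}. We again induct on $r$, with $b<N$ and $b'=\min\{Qb,N\}$. Write $w=w_{[b]}$ and $\mu=\mu_{\Sigma(b,\Lambda)}$. The measure $(\delta_{sw}-\delta_0)*\mu$ is an integral, over an interval of length $s$, of translates of $-\partial_w\mu$. Therefore
\begin{equation}\label{eq:unsmooth}
 \omega(sw)\leq sW(b,\Lambda)+2\tn{\mu-\delta_0}\leq Cs\sqrt{b/N}\,Z_b+4B+2\,\E\omega(Y).
\end{equation}
Here $Y=\sum_J\rho_J(b,\Lambda)\zeta_Jw_J$, the sum is over the intervals occurring in $\Sigma(b,\Lambda)$, and the $\zeta_J$ are independent standard Gaussians.

For $b'\leq\ell\leq N$, let $Y_\ell$ collect the terms with $\max\{b',\ell(J)\}=\ell$. This vector is supported in $[\ell]$. Its terms satisfy $\max\{b,\ell(J)/Q\}\geq\ell/Q$, and so $\rho_J(b,\Lambda)\leq M_0\sqrt{N/\ell}$. Each coordinate lies in at most $d+1$ intervals. The usual bound for Gaussian maxima thus yields
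\begin{equation}\label{eq:max}
 \E\|Y_\ell\|_\infty\leq C(d+1)M_0\sqrt{N/\ell}.
\end{equation}

Suppose that $y$ is supported in $[\ell]$ and $\|y\|_\infty=\rho$. Put $i_0=\lceil\log_2(1+\rho)\rceil$. Binary expansion gives $y=\sum_{i=1}^{i_0}2^{-i}\rho\,\eta^{(i)}+y'$, where the $\eta^{(i)}$ are sign vectors on $[\ell]$ and $\|y'\|_\infty\leq1$. The inductive hypothesis applies to every $\ell\geq b'$. By subadditivity and invariance under sign changes,
\[
 \omega(y)\leq2B+C\big(\rho\sqrt{\ell/N}+i_0M_{r-1}\big)Z_\ell.
\]
For $y=Y_\ell$, \eqref{eq:max} and Jensen's inequality give $\E i_0\leq C(d+1)$. Hence $\E\omega(Y_\ell)\leq C(d+1)M_{r-1}Z_b$. There are at most $d+1$ values of $\ell$, so $\E\omega(Y)\leq CM_rZ_b$. Substitute this in \eqref{eq:unsmooth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}(1)]
Choose $R$ with $2/R\leq\gamma-1/p$. Let $b$ be the largest power of two not exceeding $k$, so that $t/2\leq b/N\leq2t$. If $T$ is a uniform $b$-subset of $[n]$, then $\omega(mw_{[b]})=(\E\|f(x+2m\eps_T)-f(x)\|^p)^{1/p}$.

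Split $S$ at random into $S_1$ of size $b$ and $S_2$ of size $k-b$, and choose a random $S_3\subseteq S_1$ of size $2b-k$. Then
\[
 2\eps_S=\eps_{S_1}+\eps_{S_1}+(\eps_{S_2}+\eps_{S_3})+(\eps_{S_2}-\eps_{S_3}),
\]
and each of the four summands has the law of $\eps_T$. By Lemma~\ref{lem:unsmooth}, the left side of \eqref{eq:metric} is at most
\[
 4\,\omega(mw_{[b]})\leq C\big(m\sqrt{b/N}+n^\gamma\big)Z_b.
\]
If $m\geq n^\gamma\sqrt{n/k}$, then $n^\gamma\leq\sqrt2\,m\sqrt{b/N}$. Now \eqref{eq:Z} gives \eqref{eq:metric}.
\end{proof}

\section{Optimality and consequences}\label{sec:optimal}

\subsection{$K$-convexity is necessary for chaos}

\begin{proposition}\label{prop:necessary}
If $\cX_p(X)<\infty$, then $X$ is a $K$-convex $X_p$ Banach space.
\end{proposition}

\begin{proof}
Linear functions give $\cL_p(X)\leq\cX_p(X)$. If $X$ is not $K$-convex, then \eqref{eq:chaos} holds with a single constant $K$ in all finite-dimensional $L_1$ spaces. Let $U\subseteq[n]$ contain each index independently with probability $1/k$, and let $z\in\Omega_n$ be uniform. Define $h(\eps)\in L_1(U,z)$ by
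\[
 h(\eps)=\prod_{j\in U}(1+\eps_jz_j)-1.
\]
Then $\E h=0$, $\|h(\eps)\|\leq2$ and $\|D_jh(\eps)\|=1/k$. Also $P_Sh(\eps)=\prod_{j\in U\cap S}(1+\eps_jz_j)-1$ has norm at least $\mathbb P(U\cap S\neq\varnothing)\geq1/2$. Thus $1/2\leq K(k^{1/p-1}+2\sqrt t)$, which fails for $n=k^2$ and $k$ large.
\end{proof}

\subsection{Failure at the exponent $1/p$}

Fix $p>2$. Implicit constants in this subsection depend on $p$. Let $\Phi(s)=\int_0^su^{p-1}\log(e+1/u)\,du$. This function is convex, $\Phi(2s)\leq2^p\Phi(s)$, and
\[
 p^{-1}s^p\log(e+1/s)\leq\Phi(s)\leq s^p\log(e+1/s).
\]
Let $\ell_\Phi$ be the Orlicz sequence space with norm $\|b\|_\Phi=\inf\{\rho>0:\sum_l\Phi(|b_l|/\rho)\leq1\}$. The indicator of an $N$-point set has norm $\chi(N)\asymp(N\log(eN))^{1/p}$. For $F\in L_1(\{-1,1\}^{\mathbb N})$ put $\widehat F=(\E[z_lF(z)])_{l\geq1}$, and define
\[
 X=\{F\in L_1:\widehat F\in\ell_\Phi\},\qquad\|F\|_X=\|F\|_{L_1}+\|\widehat F\|_\Phi.
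\]
The logarithm prevents $\ell_\Phi$ from having an upper $p$-estimate. The next lemma shows that the defect is controlled by the $\ell_\infty$ norm, and hence, in $X$, by the $L_1$ norm.

\begin{lemma}\label{lem:orlicz}
If $\|b\|_\Phi\leq1$, then $\sum_l\Phi(|b_l|)\lesssim\|b\|_\Phi^p+\|b\|_\infty^2$.
\end{lemma}

\begin{proof}
Let $\rho=\|b\|_\Phi>0$ and $c=(p-2)/4$. Then $\sum_l|b_l|^p\log(e+\rho/|b_l|)\leq p\rho^p$, and
\[
 \log(e+1/|b_l|)\leq\log(e+\rho/|b_l|)+\log(1/\rho).
\]
If $\|b\|_\infty\leq\rho^{1+c}$, then $\log(1/\rho)\leq c^{-1}\log(e+\rho/|b_l|)$ for all $l$, so the sum in question is $O(\rho^p)$. Otherwise it is at most $p\rho^p(1+\log(1/\rho))\lesssim\rho^{2+2c}\leq\|b\|_\infty^2$, because $2+2c<p$.
\end{proof}

\begin{proposition}\label{prop:orlicz}
The space $X$ is an $X_p$ Banach space.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:sampling}, it suffices to verify \eqref{eq:first}. Take $F_1,\dots,F_n\in X$ with $[F]\leq1$, and put $b_j=\widehat F_j$. Since $L_1$ has cotype $2$, the $L_1$ part of the left side of \eqref{eq:first} is $O(1)$. Moreover,
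\begin{equation}\label{eq:three}
 t\sum_j\|b_j\|_\Phi^p\leq1,\qquad t\sum_j\|b_j\|_\infty^2\leq2,\qquad
 \Big\|\Big(t\sum_jb_j^2\Big)^{1/2}\Big\|_\Phi\leq\sqrt2.
\end{equation}
The second bound uses $\|b_j\|_\infty\leq\|F_j\|_{L_1}$ and $C_2(L_1)\leq\sqrt2$. The third follows from Khintchine's inequality in each coordinate and Jensen's inequality.

By \eqref{eq:median}, it remains to bound $\E\|\sum_j\sigma_j\eps_jb_j\|_\Phi$. The indices with $\|b_j\|_\Phi>1$ contribute at most $t\sum\|b_j\|_\Phi^p\leq1$, and we discard them. Burkholder's inequality \cite[Theorem~21.1]{Bur}, for the moderate function $\Phi$ and independent mean-zero real variables $Z_j$, gives
\[
 \E\Phi\Big(\Big|\sum_jZ_j\Big|\Big)\lesssim\Phi\Big(\Big(\sum_j\E Z_j^2\Big)^{1/2}\Big)+\sum_j\E\Phi(|Z_j|).
\]
Apply it to $Z_j=\sigma_j\eps_jb_{jl}$ and sum over the coordinates $l$. By Lemma~\ref{lem:orlicz} and \eqref{eq:three}, the resulting right side is $O(1)$. The inequality $\|b\|_\Phi\leq1+\sum_l\Phi(|b_l|)$ completes the proof.
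\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}(2)]
Define $f:G\to X$ by
\[
 f(x)=\prod_{l=1}^n\Big(1+z_l\cos\frac{\pi x_l}{4m}\Big).
\]
Then $\|f(x)\|_{L_1}=1$, and the coordinates of $\widehat{f(x)}$ are the $n$ cosines followed by zeros. Hence $A(f)\lesssim k^{1/p}/m$ and $B(f)\leq2+\chi(n)/m$. The long jump changes the signs of the cosines indexed by $S$. Their absolute values have mean at least $1/2$, so by Jensen's inequality the left side of \eqref{eq:metric} is at least $\chi(k)$.

If $K=\cM_p(X;1/p)$ were finite, we would have
\[
 \chi(k)\lesssim K\big(k^{1/p}+m\sqrt t+\sqrt t\,\chi(n)\big)
 \qquad\text{for }m=\lceil n^{1/p}\sqrt{n/k}\,\rceil.
\]
Fix an integer $r$, take $n=rk$, divide by $\chi(k)$, and let $k\to\infty$. The first two terms on the right tend to zero, leaving $1\lesssim Kr^{1/p-1/2}$. This is false for large $r$. Since $\cM_p(X;\gamma)$ is nonincreasing in $\gamma$, Theorem~\ref{thm:critical} follows.
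\end{proof}

\subsection{A coarsely universal space of cotype $2$}

Let $(M,d)$ be a metric space. Let $B_i(a)$ be the closed ball of radius $2^i$ about $a$, and put $A_i(a)=B_{i+1}(a)\setminus B_{i-2}(a)$. We repeatedly use that $d(a,x)\leq2^i$ implies $B_i(x)\subseteq B_{i+1}(a)$. For a finitely supported probability measure $\nu$ on $M$, put
\[
 \theta_i^\nu(x)=\nu(B_i(x))^{1/2},\qquad w_i^\nu(a)=1/\theta^\nu_{i+2}(a).
\]
For a finitely supported signed measure $\mu$ of total mass zero, define
\[
 Z_\nu(\mu)=\sum_{i\geq0}\int|\mu(B_i(a))|\,w_i^\nu(a)\,d\nu(a),\qquad
 \|\mu\|=\|\mu\|_{\ell_1}+\sup_\nu Z_\nu(\mu).
\]
If $a\in B_{i+1}(x)$, then $w_i^\nu(a)\leq1/\theta_{i+1}^\nu(x)$. This gives
\begin{equation}\label{eq:balls}
 \int_{B_{i'}(x)}w_i^\nu\,d\nu\leq\theta_{i'}^\nu(x)\quad(i'\leq i+1),\qquad
 \sum_{i\geq0}\int_{A_i(x)}w_i^\nu\,d\nu\leq6.
\end{equation}
Indeed, the $i$th term of the sum is at most $2(\theta_{i+1}^\nu(x)-\theta_{i-2}^\nu(x))$, and these bounds telescope.

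\begin{lemma}\label{lem:distance}
For $x\neq y$, one has $\|\delta_x-\delta_y\|\asymp\log(2+d(x,y))$.
\end{lemma}

\begin{proof}
Let $D=d(x,y)$. By \eqref{eq:balls}, each scale with $2^i<2D$ contributes at most $2$ to $Z_\nu(\delta_x-\delta_y)$. If $2^i\geq2D$ and $B_i(a)$ contains exactly one of $x,y$, then $a\in A_i(x)$. These scales therefore contribute at most $6$ in total. Conversely, $Z_{\delta_x}(\delta_x-\delta_y)\geq\log_2D$ and $\|\delta_x-\delta_y\|_{\ell_1}=2$.
\end{proof}

In particular, the norm is finite. Let $Y$ be the completion. For a fixed $x_0\in M$, the map $\phi(x)=\delta_x-\delta_{x_0}$ satisfies \eqref{eq:log}.

\begin{proposition}\label{prop:cotype}
One has $C_2(Y)\leq13\sqrt2$.
\end{proposition}

\begin{proof}
Take finitely supported $\mu_1,\dots,\mu_n$ of mass zero, finitely supported probability measures $\nu_1,\dots,\nu_n$, and numbers $\alpha_j>0$ with $\sum\alpha_j^2=1$. Put
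\[
 \nu=\sum_j\alpha_j^2\nu_j,\qquad s(x)=\Big(\sum_j\mu_j(\{x\})^2\Big)^{1/2}.
\]
Write $\theta_i,w_i$ for the quantities attached to $\nu$, and $\theta_i^j,w_i^j$ for those attached to $\nu_j$. Then
\begin{equation}\label{eq:squares}
 \sum_j\alpha_j^2\,\theta_i^j(x)^2=\theta_i(x)^2.
\end{equation}
Call a pair $(a,i)$ \emph{good} if $\theta_{i+3}(a)\leq2\theta_{i-1}(a)$, and \emph{bad} otherwise. For $a'\in B_{i-1}(a)$, the balls $B_i(a)$ and $B_i(a')$ differ only within $A_i(a)$. So for $a$ in the support of $\nu$,
\[
 |\mu_j(B_i(a))|\leq|\mu_j|(A_i(a))+
 \begin{cases}
 |\mu_j|(B_{i-2}(a))&\text{if $(a,i)$ is bad},\\[2pt]
 \displaystyle\frac1{\theta_{i-1}(a)^2}\int_{B_{i-1}(a)}|\mu_j(B_i(a'))|\,d\nu(a')&\text{if $(a,i)$ is good}.
 \end{cases}
\]
This bounds $\sum_j\alpha_jZ_{\nu_j}(\mu_j)$ by three contributions.

\emph{The annuli.} Since $x\in A_i(a)$ if and only if $a\in A_i(x)$, \eqref{eq:balls} bounds their contribution by $6\sum_x\sum_j\alpha_j|\mu_j(\{x\})|\leq6\sum_xs(x)$.

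\emph{The bad pairs.} Fix $x$ and $i$, and suppose that $(a,i)$ is bad for some $a\in B_{i-2}(x)$. Then $B_{i-2}(x)\subseteq B_{i-1}(a)$ and $B_{i+3}(a)\subseteq B_{i+4}(x)$, so $\theta_{i+4}(x)\geq2\theta_{i-2}(x)$. By \eqref{eq:balls} and \eqref{eq:squares}, the point $x$ at scale $i$ contributes at most
\[
 \sum_j\alpha_j|\mu_j(\{x\})|\,\theta^j_{i-2}(x)\leq s(x)\theta_{i-2}(x)\leq s(x)\big(\theta_{i+4}(x)-\theta_{i-2}(x)\big).
\]
Summing over $i$ and $x$ gives at most $6\sum_xs(x)$.

\emph{The good pairs.} If $(a,i)$ is good and $a'\in B_{i-1}(a)$, then $B_{i+2}(a')\subseteq B_{i+3}(a)$, so $\theta_{i-1}(a)^{-2}\leq4w_i(a')^2$. Integrate first in $a$ and use \eqref{eq:balls}. The contribution is at most
\begin{align*}
 &4\sum_{i\geq0}\int w_i(a')^2\sum_j\alpha_j\theta_{i-1}^j(a')\,|\mu_j(B_i(a'))|\,d\nu(a')\\
 &\qquad\leq4\sum_{i\geq0}\int w_i(a')\Big(\sum_j\mu_j(B_i(a'))^2\Big)^{1/2}d\nu(a'),
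\end{align*}
by the Cauchy--Schwarz inequality, \eqref{eq:squares}, and $\theta_{i-1}w_i\leq1$.

Also $\sum_j\alpha_j\|\mu_j\|_{\ell_1}\leq\sum_xs(x)$. With $\mu_\eps=\sum_j\eps_j\mu_j$, Khintchine's inequality now gives
\[
 \sum_j\alpha_j\big(\|\mu_j\|_{\ell_1}+Z_{\nu_j}(\mu_j)\big)
 \leq13\sqrt2\,\E\|\mu_\eps\|_{\ell_1}+4\sqrt2\,\E Z_\nu(\mu_\eps)\leq13\sqrt2\,\E\|\mu_\eps\|.
\]
Take the supremum over the $\nu_j$ and the $\alpha_j$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:cotype}]
Take $M=\ell_\infty$ and $X=L_1(Y)$. By Minkowski's inequality, $C_2(X)\leq C_2(Y)$. Equip $G$ with the maximum of the cyclic distances in the coordinates, and embed it isometrically in $M$. Let $U\subseteq[n]$ contain each index independently with probability $1/k$. Define $f(x)\in L_1(U;Y)$ by $f(x)(U)=\phi(x\1_U)$.

By \eqref{eq:log}, $d_j(f)\lesssim1/k$ and $B(f)\lesssim1$. Since $U$ meets $S$ with probability at least $1/2$, the left side of \eqref{eq:metric} is at least a universal multiple of $\log(2+4m)$. For $k=m^2$ and $n=m^4$, we have $m=\sqrt{n/k}$ and $m[A(f)+\sqrt tB(f)]\lesssim1$. Letting $m\to\infty$ gives $\cM_p(X;0)=\infty$.
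\end{proof}

The same embedding applies to the metric cotype $2$ inequality of Mendel and Naor \cite{MN}. If that inequality holds in $Y$ with a fixed constant in dimension $n$ at scale $m$, then testing it on $\phi$ gives $\sqrt n\log(2+m)\lesssim m$. Thus cotype $2$ does not imply metric cotype $2$ at the sharp scale $m=O(\sqrt n)$.

\section{Further remarks and comparison with previous work}\label{sec:remarks}

\subsection{Positive results at the sharp scale}

Naor \cite{Naor} observed that his proof applies to $X_p$ Banach spaces with dimension-free Riesz transform bounds. Cano-M\'armol, Conde-Alonso and Parcet \cite{CCP} treated noncommutative $L_p$ spaces for $p\geq2$. Theorem~\ref{thm:chaos} replaces these hypotheses by a necessary and sufficient condition for the chaos inequality.

The factorization \eqref{eq:factor}, and its combination with a Rosenthal inequality, are taken from \cite{ZY}. The boundedness of $(D_j\Delta^{-1})_j$ in $K$-convex spaces is known; see \cite{NS02,IV,Vol}. Formula \eqref{eq:integral} is a form of the identity in \cite{IVV}. We proved Lemma~\ref{lem:gradient} because a constant independent of $p$ is needed. Nonlinear smoothing of cuts was introduced by Cheng, Wang and Xiang \cite{CWX} to prove sharp metric cotype for $L_1$.

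\subsection{General targets}

Smoothing a function, applying a linear inequality, and estimating the error is the scheme of \cite{MN,GMN,NS}. The new point in Section~\ref{sec:metric} is the comparison \eqref{eq:order}. It lets the smoothing left over from one block size serve at the next, so that the approximation error is never multiplied by a ratio of block sizes.

Cheng and Liu \cite{CL} recently constructed, for every $q>2$, coarsely universal spaces of cotype $q$, using Lipschitz-free spaces over snowflakes. Their embeddings are also uniform, whereas ours is only coarse. Their estimate does not reach $q=2$, which is the case we need in order to obtain \eqref{eq:linear} for all $p$. The norm in Section~\ref{sec:optimal} is built differently.

\subsection{Scope}

Theorem~\ref{thm:critical} concerns conditions on $m$ that are valid for all $k$, and its counterexample uses $k$ proportional to $n$. We do not determine the optimal scale separately for $k$ much smaller than $n$. For $p=2$ we prove only that every $\gamma>1/2$ suffices and that $\gamma=0$ does not. We also do not characterize the individual spaces with $\cM_p(X;0)<\infty$. The case of $L_1$ shows that this class is strictly larger than the class in Theorem~\ref{thm:chaos}.

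\end{document}
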